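\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ent}{h_{\mathrm{top}}}
\newcommand{\Tube}{\mathcal{N}}
\newcommand{\Reset}{\mathsf{R}}
\newcommand{\Kick}{\mathsf{K}}
\newcommand{\Drain}{\mathsf{U}}
\newcommand{\Push}{\mathsf{P}}

\title[Topological entropy on simply connected manifolds]{Topological Entropy of $C^r$ Diffeomorphisms on Simply Connected Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for each finite $r$, every orientation-preserving diffeomorphism of a closed simply connected manifold of dimension at least four is isotopic to $C^r$ diffeomorphisms of arbitrarily small topological entropy. In particular Shub's entropy conjecture for diffeomorphisms, which is true in dimension at most three, is false in dimension four, for instance on the K3 manifold.
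\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the extent to which the topological entropy $\ent(f)$ of a map can be bounded below by counting preimages.

For preimages of points the count is reliable. Misiurewicz and Przytycki \cite{MP} showed that a $C^1$ self-map of a closed oriented manifold has entropy at least $\log|\deg f|$. Bobok and Nitecki \cite{BN} found that on a tree continuity suffices: the entropy is at least $\log k$ when every point has two or more preimages and only countably many have fewer than $k$.

Homology provides a similar count for cycles. For a diffeomorphism $f$ of a closed oriented manifold $M$, the spectral radius $\operatorname{sp}(f_*)$ of its action on $H_*(M;\R)$ is the largest growth rate of the intersection number of one cycle with the iterated preimages of another. Shub's \emph{entropy conjecture} \cite{Shub} asserts that every $C^1$ diffeomorphism of a closed manifold satisfies
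\begin{equation}\label{eqn:shub}
	\ent(f)\geq\log\operatorname{sp}(f_*).
\end{equation}

Manning's theorem on first homology \cite{Manning}, together with Poincar\'e duality, gives \eqref{eqn:shub} for all homeomorphisms in dimension at most three. In higher dimensions it can fail for homeomorphisms \cite{Pugh}. Yomdin \cite{Yomdin} proved \eqref{eqn:shub} for $C^\infty$ maps, and Liao, Viana and Yang \cite{LVY} proved it for $C^1$ diffeomorphisms away from homoclinic tangencies. A recent preprint of OpenAI \cite{OpenAI} constructs a \emph{noninvertible} $C^1$ map violating \eqref{eqn:shub}, on the product of a circle with several two-spheres. For diffeomorphisms the conjecture is recorded as open by Wang and Wilkinson \cite{WW2}. Following Shub and Sullivan \cite{SS}, they study how closely the bound can be approached by smooth diffeomorphisms in an isotopy class on a simply connected manifold \cite{WW1,WW2}.

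We show that in finite smoothness such an isotopy class imposes no positive lower bound at all.

\begin{theorem}\label{thm:main}
Let $M$ be a closed simply connected smooth manifold of dimension $m\geq4$, and let $1\leq r<\infty$ and $\varepsilon>0$. Every orientation-preserving diffeomorphism of $M$ is isotopic, through $C^r$ diffeomorphisms, to a $C^r$ diffeomorphism $f$ with
$$\ent(f)<\varepsilon.$$
\end{theorem}

By Yomdin's theorem we cannot allow $r=\infty$. We do not claim that entropy zero is attained.

Our strategy is as follows. In \S\ref{sec:shears} we write the iterates of a planar horseshoe as products of a \emph{bounded} number of shears, varying smoothly with the number of iterates; this uses one additional dimension. In \S\ref{sec:tube} we follow \cite{SS} to reach a diffeomorphism whose recurrence consists of a sink, a source and horseshoes, and we attach to the horseshoes a tube running to the sink. Pushing the core of this tube backward along its whole length would destroy the horseshoes. But the tube becomes exponentially thin, and such a push is far from differentiable at the sink. So in \S\ref{sec:counter} we push only at rare moments, timed by a counter stored in a stable coordinate, and show that the surviving recurrence has small entropy. In \S\ref{sec:walls} we use the shears to make these rare pushes $C^r$ small, and in \S\ref{sec:main} we complete the proof by blowing up the sink to a ball. Only two stable and two unstable directions are needed, which is why the method reaches dimension four.

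The idea of paying for exponentially complicated perturbations by exponentially small amplitudes, later amplified, goes back to Misiurewicz \cite{Mis}. It is combined with a slowing clock in \cite{OpenAI}. Our markers are a variant of Krieger's \cite{Krieger}.

We end the introduction with the example which settles the conjecture for diffeomorphisms in each dimension.

\begin{corollary}
Let $1\leq r<\infty$. The estimate \eqref{eqn:shub} holds for all $C^r$ diffeomorphisms of closed $m$-manifolds if and only if $m\leq3$.
\end{corollary}

\begin{proof}
Let $E$ be an elliptic curve. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ induces an automorphism of the Kummer surface of $E\times E$, a simply connected four-manifold, and has the eigenvalue $(7+3\sqrt5)/2$ on its second homology. Theorem \ref{thm:main} gives a counterexample in its isotopy class. For $m>4$, take the product with the identity map of a torus. The case $m\leq3$ is Manning's.
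\end{proof}

\section{Horseshoes via Shears}\label{sec:shears}

This section makes no reference to $M$. From now on $r$ is a fixed integer, and maps are $C^\infty$ unless stated otherwise. A \emph{cutoff for $I$ in $I'$} is a function with values in $[0,1]$, equal to $1$ on $I$ and supported in the interior of $I'$. We fix a cutoff $\omega$ for $[-\frac12,\frac12]$ in $[-1,1]$, and apply it to a vector by taking the product over the coordinates. We also fix a nondecreasing function $\chi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\subsection{Planar systems}

\begin{definition}
A \emph{planar system} consists of a finite directed graph whose vertices are multiples of $10$, a number $\lambda\geq1000$, and for each edge $e\colon c\to c'$ numbers
$$h_e\in[c-\tfrac14,c+\tfrac14],\qquad y_e\in[c'-\tfrac14,c'+\tfrac14],\qquad \alpha_e\in\{0,1,2,3\}.$$
The $h_e$ must be at least $1000/\lambda$ apart, and so must the $y_e$. Let $Q$ be the union of the squares $[c-1,c+1]^2$. On the \emph{strip} $S_e=\{|y-c|\leq1,\ |h-h_e|\leq1/\lambda\}$ define
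\begin{equation}\label{eqn:phi}
	\varphi(y,h)=\bigl(y_e+(-1)^{\alpha_e}(y-c)/\lambda,\ c'+(-1)^{\alpha_e}\lambda(h-h_e)\bigr).
\end{equation}
\end{definition}

The domain of $\varphi^n$ is a union of strips $S_w$, one for each path $w$ of length $n$. On $S_w$ it has the form \eqref{eqn:phi} with data $\lambda^n,h_w,y_w,\alpha_w$, where $\alpha_w$ is the residue modulo $4$ of the sum of the $\alpha_e$ along $w$. The $h_w$ are at least $999\lambda^{-n}$ apart, and so are the $y_w$. For $t>0$ let $Q_t=\bigcup_w\varphi^n(S_w)$ with $n=\lceil t\rceil$, and for $t\leq0$ let $Q_t=Q$.

The maximal invariant set $\Lambda$ is a subshift of finite type: the \emph{letter} $x_j$ of a point $x$ is the edge $e$ with $\varphi^jx\in S_e$. Prescribing the letters for $-n\leq j<n$ defines a square of side $2\lambda^{-n}$, called an \emph{$n$-box}. It meets $\Lambda$ only in its concentric half. If a subset of $\Lambda$ is determined by these letters, its \emph{$n$-bump} is the sum of the copies of $\omega$ rescaled to the $n$-boxes which meet it.

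A \emph{shear} of the plane adds to one coordinate a compactly supported function of the other, called its \emph{coefficient}. Affine coefficients are understood to be cut off outside the region where they are used. A \emph{word} is a finite sequence of shears, and also denotes their product. For a word $W$ we write $W^s$, $0\leq s\leq1$, for the path from the trivial word to $W$ in which the coefficients are switched on one after another, in the order in which the shears act. We take this path to be constant within $\frac1{10}$ of its ends.

The map $j_s(y,h)=(\lambda^{-s}h,-\lambda^sy)$ is the word with the three coefficients $\lambda^{-s}h$, $-\lambda^sy$, $\lambda^{-s}h$. We have
$$j_s^2=-I,\qquad A_s:=j_sj_0^{-1}=\operatorname{diag}(\lambda^{-s},\lambda^s).$$
Define a word $B_n$ by the following four operations.
\begin{enumerate}
\item Apply $A_n$. The strips $S_w$ become unit squares in the coordinates $(\lambda^ny,h)$, up to a factor $2$, and their centers are at least $999$ apart in $h$.
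\item Shear in $y$ to bring the center of each to $y=y_w$. Now they are equally far apart in both coordinates, so that shears can act on each independently.
\item Apply $j_n^{2\alpha_w}$ to each, about its center.
\item Shear in $h$ to bring each to $\varphi^n(S_w)$.
\end{enumerate}
Then $B_n=\varphi^n$ on the strips, and its length is bounded independently of $n$.

We extend $\varphi$ to the plane as $B_1$, and set
$$\varphi_{n+\theta}=\varphi^n\circ B_1^\theta\qquad(n\in\Z,\ 0\leq\theta\leq1).$$
Thus $\varphi_{t+1}=\varphi\circ\varphi_t$. Fix $M_0$ such that the sets $\varphi_\theta^{-1}(Q)$, $0\leq\theta\leq1$, lie in $(-M_0,M_0)^2$.

\subsection{Short families of words}

Add a third coordinate $\zeta$, and allow coefficients to depend on it. Planar words are understood to be cut off at a fixed large value of $|\zeta|$. Define the \emph{tilt} $E(y,h,\zeta)=(y,h,\zeta+\tilde y)$, where $\tilde y$ is a fixed compactly supported function of $y$, equal to $y$ for $|y|\leq M_0+1000$. From now on words may also contain \emph{tilted shears} $E^{-1}YE$, where $Y$ is a shear in $y$. If $Y$ has coefficient $-\gamma(h)$ with $|\gamma|\leq1000$, then for $|y|\leq M_0$ and bounded $\zeta$,
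\begin{equation}\label{eqn:lift}
	Y^{-1}E^{-1}YE(y,h,\zeta)=(y,h,\zeta+\gamma(h)).
\end{equation}
We call this word the \emph{lift} by $\gamma$.

\begin{definition}
A collection of words indexed by $n$, possibly with further indices and smooth parameters, is \emph{short} if there are constants $\ell\geq10$ and $C$ such that
\begin{enumerate}
\item each word has at most $\ell$ shears;
\item the shears and their coefficients are supported in $|\zeta|\leq\ell$;
\item each coefficient is supported in a ball of radius $e^{Cn}$ about the origin and has $C^r$ norm at most $e^{Cn}$, the parameters being counted among the variables.
\end{enumerate}
We write $W\sim W'$ on a set if $W$ and $W'$ are joined by a short path of words which all agree on that set.
\end{definition}

We pad words with trivial shears so that they all have the same pattern of types. The padding is immaterial, since a shear can be moved across trivial ones by transferring its coefficient linearly. Note that $WW^{-1}\sim1$, by way of $W^s(W^s)^{-1}$.

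\begin{lemma}\label{lem:step}
$B_nB_1\sim B_{n+1}$ on the union of the sets $S_w\times[-4,4]$, where $w$ has length $n+1$.
\end{lemma}

\begin{proof}
Let $W_0=B_nB_1$. Let $W_1$ be defined like $B_{n+1}$, except that for a path $w=ew'$ we use $\alpha_e+\alpha_{w'}$ without reducing it modulo $4$.

\emph{One strip.} Fix $w$. Each shear of $W_0$ or $W_1$ is affine on the corresponding image of $S_w$. Deform its coefficient linearly to this affine function. Then shrink the constant terms to zero, appending two shears by constants which keep the product unchanged on $S_w$. Apart from these two shears, we reach the words
$$j_n^{2\alpha_{w'}}A_n\,j_1^{2\alpha_e}A_1\qquad\text{and}\qquad j_{n+1}^{2\alpha_{w'}+2\alpha_e}A_{n+1}.$$
The subscript of an even power of $j_s$ can be varied without changing the product. The pair $A_n,A_1$ can be deformed through $A_{n-s},A_{1+s}$ to $A_0,A_{n+1}$, and $A_0\sim1$. Hence there is a short path $W_w(s)$, $0\leq s\leq1$, of planar words from $W_0$ to $W_1$, all equal to $\varphi^{n+1}$ on $S_w$.

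\emph{All strips.} Consider the words
$$W_0\,Z^{-1}W_0^{-1}\,W\,Z.$$
Here $Z$ is the lift by a function which is constant on each strip, and $W$ is an untilted word whose coefficients are those of $W_0$ for $|\zeta|\leq4$ and those of $W_1$ for $|\zeta-10|\leq4$. Any two such $W$ are joined by linear interpolation. This does not affect a strip whose lift is $0$ or $10$.

Start with $Z$ trivial, so that the displayed word is $\sim W_0$. Take the strips in turn. For $S_w$, first deform $W$ to $W_w(\chi(\zeta-4))$, and then raise the lift of $S_w$ from $0$ to $10$. When all strips are raised, deform $W$ linearly to $W_1$ and shrink $Z$. We reach $W_0W_0^{-1}W_1\sim W_1$. The number of stages is at most exponential in $n$, so the path remains short when they are fitted into a unit interval. Thus $W_0\sim W_1$.

\emph{Reduction modulo $4$.} It remains to remove $j^8$, where $j=j_{n+1}$, at some of the squares in operation (3). This is the belt trick. Center the coordinates at such a square. Shears in $h$ and lifts give a word $G$ which acts near it as $(y,h,\zeta)\mapsto(y,-h,-\zeta)$, without disturbing the other squares. For a linear planar shear $Y$ we have $GYG^{-1}=Y^{-1}$ as maps. Scaling the coefficient of $Y$ by $s$ in $GYG^{-1}$ and by $1-s$ in $Y^{-1}$, and multiplying, shows that $GYG^{-1}\sim Y^{-1}$. Since $j$ is a palindrome, $j^{-4}\sim Gj^4G^{-1}$. Since $j^4=I$ as a map, we may shrink $G$ to get $j^{-4}\sim j^4$. So $j^8\sim1$, and $W_1\sim B_{n+1}$.
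\end{proof}

\begin{prop}\label{prop:words}
Given \emph{switching times} $p_n\in\{n+1,n+\frac32\}$, there is a family of words $X_p$, smooth in $p\geq3$ and short with $n=p$, such that
\begin{enumerate}
\item $X_p(x,\zeta)=(\varphi_px,\zeta)$ whenever $\varphi_px\in Q_p$ and $|\zeta|\leq4$;
\item the tilted shears of $X_p$ are trivial unless $p$ is within $\frac1{10}$ of a switching time.
\end{enumerate}
The constants $\ell$ and $C$ do not depend on the switching times.
\end{prop}

\begin{proof}
Between $p_{n-1}$ and $p_n$ use $B_n\varphi_{p-n}$. Near $p_n$ this is $B_nB_1\varphi_{p-n-1}$, and Lemma \ref{lem:step} deforms it to $B_{n+1}\varphi_{p-n-1}$.
\end{proof}

\subsection{Standard fields}

We will confine shears to bounded regions by the Muller--Tsuboi trick (see for instance \cite{Navas}). For a bounded open interval $I$, take an increasing diffeomorphism $\psi_I\colon\R\to I$ such that, for large $|v|$, the distance from $\psi_I(v)$ to the nearer end of $I$ is $s=1/\log\log|v|$. Let $V_I$ and $W_I$ be the images of $v\partial_v$ and $\partial_v$. Near the ends
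$$V_I=-s^2e^{-1/s}\partial_s,\qquad W_I=\pm e^{-e^{1/s}}V_I,$$
so both extend smoothly by zero. Conjugation by the time $-T$ map of $V_I$ multiplies $W_I$ by $e^{-T}$. The derivatives of $v=\psi_I^{-1}$ grow at most polynomially in $|v|$. We call $W_I$ a \emph{standard field}, and also regard it as a function on $I$. When $I$ has length greater than $1$, we choose $W_I=1$ except within $\frac14$ of the ends.

\section{The Tube}\label{sec:tube}

In this section we put the given diffeomorphism in a normal form. This is the only place where simple connectivity is used.

\begin{prop}\label{prop:tube}
Every orientation-preserving diffeomorphism of $M$ is isotopic to a diffeomorphism $g$, with a fixed sink $o$ and a fixed source, for which there are a planar system, an integer \emph{index} for each component of its graph, and an embedding in $M\setminus\{o\}$ of the \emph{tube}
$$\Tube=\{(x,b,t):\ t\geq-1,\ x\in Q_t,\ b\in[-1,1]^{m-3}\}$$
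with the following properties.
\begin{enumerate}
\item\label{tube1} $g(x,b,t)=(\varphi x,\hat b,\hat t)$ whenever $x$ lies in a strip and the right side lies in $\Tube$. The map $t\mapsto\hat t$ is increasing and has one fixed point, which is repelling and lies in $(-1,0)$. On each component $b=(b^-,b^+)$, the coordinate $b_1$ belongs to $b^-$, and $b\mapsto\hat b$ multiplies $b^-$ by a factor in $(0,1]$ and $b^+$ by a factor in $[1,\infty)$. For $t\geq0$ we have $\hat t=t+1$ and $\hat b=b$.
\item\label{tube2} If an orbit segment begins and ends in $\Tube$, then either the index has decreased, or every step of the segment is given by \eqref{tube1}.
\item\label{tube3} Every ergodic measure of $g$ is carried by the sink, by the source, or by the set where $x\in\Lambda$, $b=0$ and $\hat t=t$.
\item\label{tube4} There are polar coordinates $S^{m-1}\times(t_1,\infty)$ about $o$ in which $g$ is the translation $D(\xi,t)=(\xi,t+1)$. In a chart $\R^{m-1}\subset S^{m-1}$, the point $(x,b,t)$ of the tube has coordinates $(\varphi_t^{-1}x,b,t)$, provided $t$ is large and $x$ lies in an $n$-box with $n\geq t+2$.
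\end{enumerate}
\end{prop}

\begin{proof}
\emph{General position.} Take a Morse--Smale descending gradient flow $\Psi_s$ of a self-indexing Morse function with one minimum $o$ and one maximum. We require that in a chart at each critical point it multiplies the unstable coordinates by $e^s$ and the stable ones by $e^{-s}$. Let $K_i$ be the union of the unstable manifolds of index at most $i$, and $K^i$ the union of the stable manifolds of index at least $i$. These sets are compact.

The sets $K_1$ and $K^{m-1}$ are graphs. Since $m\geq4$, homotopic embeddings of a graph are isotopic, and $M\setminus K_1$ is simply connected. We can therefore isotope the given map $g$ so that $g(K_1)$ lies in the basin of $o$, and then, by an isotopy supported off $K_1$, so that $g^{-1}(K^{m-1})$ lies in the unstable manifold of the maximum. We also make $g$ the identity near $o$. After a small perturbation, $g(K_i)$ misses $K^{i+1}$ and meets $K^i$ transversally in finitely many points. There are no such points for $i=1$ or $i=m-1$.

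At a critical point of index $i\in[2,m-2]$, write the positively oriented chart as $(y,h,\nu,b^-,b^+)$, where $y,b^-$ are stable and $h,\nu,b^+$ are unstable. Choose the positive $\nu$-axis in the basin of $o$. We may compose $g$ on the right with isotopies which preserve the unstable manifolds of index $i$ and are supported near compact parts of them, and similarly on the left with stable manifolds. This creates no new intersections. These manifolds are Euclidean spaces of dimension at least two. So for each point $e\in g(K_i)\cap K^i$ we can arrange that near $g^{-1}(e)$
\begin{equation}\label{eqn:local}
	g(y,h,\nu,b)=(y_e\pm y,\ \pm(h-h_e),\ \nu,\ b),
\end{equation}
where $g^{-1}(e)=(0,h_e,0,0)$, the sign is that of the intersection, and the numbers $h_e,y_e$ are small and distinct.

Extend the linear coordinates over each unstable manifold by the flow. The half-line $R_e$ issuing from $g^{-1}(e)$ in the direction $\partial_\nu$ converges to $o$. Near its initial point, $g$ maps it into the basin of $o$. Since $K^2$ has codimension two, a last perturbation makes $g(R_e)\setminus\{e\}$ disjoint from $K^2$.

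\emph{The horseshoes.} Consider $\Psi_Tg\Psi_T$ for large $T$. Its orbits are chains of flow segments of duration $2T$, joined by $g$. Each segment passes very close to a critical point. If this point has index $i$, the segment begins near $K^i$ and ends near $K_i$. So the indices do not increase from one segment to the next, however they are chosen. An index other than $0$ or $m$ can be repeated only across a junction of the form \eqref{eqn:local}, and a segment between two such junctions stays in a single chart. The indices $0$ and $m$ contribute just a sink and a source.

Magnify the charts by $e^T$, call their unit cubes \emph{blocks}, and put $\lambda=e^{2T}$. An orbit segment which begins and ends in blocks of the same index stays in the blocks. On it the map is \eqref{eqn:phi} in $x=(y,h)$, after translating the squares apart, while
$$(\nu,b^-,b^+)\mapsto(\lambda\nu,\ \lambda^{-1}b^-,\ \lambda b^+).$$
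This gives a planar system, in which so far only the parities of the $\alpha_e$ are specified, and it proves \eqref{tube3}.

Follow a point with $x\in\Lambda$, $b=0$, $\nu>0$ until $\nu$ is too large for \eqref{eqn:local} to apply. The current flow segment then ends close to the closure of some $R_e$, and away from its initial point. So the next segment begins away from $K^2$ and has index at most $1$. The orbit never returns to a block and converges to $o$. We now rename $\Psi_Tg\Psi_T$ as $g$.

\emph{The tube.} By compactness, the last conclusion persists for $1/\lambda<\nu\leq1$ when $x$ is close to $\Lambda$ and $b$ is small. So we replace the squares by the $n$-boxes which meet $\Lambda$, for a large $n$. Magnified and translated apart, they again form a planar system. We extend the coordinates to $\nu>1$ by iterating $g$ along the strips. This is injective, because those orbits do not return.

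Let $t$ be an increasing function of $\nu$, equal to $-1$ at $\nu=-1$ and to $\log_\lambda\nu$ for $\nu\geq1$. Let $\bar\nu\geq\max(\nu,\frac12)$ be a nondecreasing function of $\nu$, constant for $\nu\leq\frac12$ and equal to $\nu$ for $\nu\geq1$. Replace $(b^-,b^+)$ by a large constant multiple of $(\bar\nu b^-,b^+/\bar\nu)$. This gives \eqref{tube1}. Every point of $\Tube$ is reached from a block by steps inside $\Tube$, and the coordinates $|\nu|$ and $|b^\pm|$ are monotone along orbits in the blocks. So \eqref{tube2} follows from the corresponding statement about blocks.

\emph{The end of the tube.} Near $o$ the map $g$ is a homothety, so the orbit space of its punctured basin is $S^{m-1}\times\R/\Z$. The orbits through the tube fill a neighborhood of the suspension of $\varphi|\Lambda$ in this space. After trimming the edges of the strips, the neighborhood is a handlebody with a $0$-handle for each square and a $1$-handle for each strip. The formula $(\varphi_t^{-1}x,b,t\bmod1)$ gives a second embedding of the same handlebody, with the same orientation if the chart is suitably chosen.

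As $S^{m-1}$ is simply connected, the lifts of the two embeddings to $S^{m-1}\times\R$ are equivariantly homotopic. As $m\geq4$, this homotopy can be replaced by an ambient isotopy, after which they agree on the $0$-handles and on the cores of the $1$-handles. On each $1$-handle they then differ by an element of $\pi_1SO(m-1)=\Z/2$. Changing $\alpha_e$ by $2$ adds a full twist to the second embedding along the handle $e$. So for a suitable choice of the $\alpha_e$ the embeddings are isotopic. Lift the isotopy and use it to conjugate $g$ in a punctured neighborhood of $o$, cutting it off for small $t$. The lift commutes with $D$, so $g$ is unchanged near $o$, and \eqref{tube4} holds.
\end{proof}

\section{The Counter}\label{sec:counter}

In this section we modify $g$ inside the tube to obtain a diffeomorphism $F$ of $M\setminus\{o\}$ whose invariant measures all have small entropy. Let $d\geq2$ bound the number of edges. Given $\beta\in(0,\frac1{10})$, choose an integer $K\geq1/\beta$, an integer $N$ with $2^N\geq2^{11}(K+3)$, and an odd integer $q>10\ell$, where $\ell$ comes from Proposition \ref{prop:words}. Set
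$$n_k=2^{k-N},\qquad\delta_k=2^{k-N-16},\qquad J=2^{N+30}q,\qquad\eta=\frac1{10JM_0}.$$
Two further constants, $\Gamma$ and then $k_0$, will be taken large. We put $t_*=2^{k_0+4}$.

\subsection{Markers}

Call a position $j$ in a sequence of letters \emph{$k$-aperiodic} if the string of length $Kn_k$ beginning there has no period $\leq n_k$. Suppose that $j$ is $k$-aperiodic, and that its string is lexicographically smaller than those at all other $k$-aperiodic positions within distance $n_k$. Then we call the position $j+(K+2)n_k$ a \emph{$k$-marker}.

\begin{lemma}\label{lem:markers}
\begin{enumerate}
\item Distinct $k$-markers are more than $n_k$ apart.
\item Whether $i$ is a $k$-marker depends only on the letters in $[i-(K+3)n_k,\,i-n_k)$.
\item Every $k$-aperiodic position is within $\Delta_k=n_k(d^{Kn_k}+K+2)$ of a $k$-marker.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements are immediate. Two $k$-aperiodic positions within distance $n_k$ carry different strings. So we can pass repeatedly to a nearby aperiodic position with a smaller string, and reach a local minimum in fewer than $d^{Kn_k}$ steps.
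\end{proof}

Call a position \emph{$k$-free} if there is no $k'$-marker within distance $\delta_k$ of it for any $k'$ with $|k'-k|\leq9$. This depends only on the preceding $2^{k-1}$ letters. A point $x$ is called $k$-free, or a $k$-marker, if the position $0$ is.

\subsection{The modified map}

Write $b=(b_1,b')$; for $m=4$ there is no $b'$. Put
$$z=e^{1/b_1},\qquad\Theta=z+t,\qquad u=\Gamma^{-1}\log\Theta,$$
with $z=\infty$ for $b_1\leq0$. We call $\Theta$ the \emph{counter}: for $t\geq0$ each application of $g$ advances it by $1$. We define four diffeomorphisms. Each is supported in the interior of $\Tube$ and leaves $x$ unchanged.

\emph{The resets} $\Reset$ fix $t$ and $b'$, and subtract from $\Theta$ the amount
$$\sum_{k\geq k_0}\rho_k\,\beta_k(x)\,\omega(b')\,\omega_1(u/2^k)\,\omega_2(t/2^k),\qquad\rho_k=(2\Delta_k+1)/\beta.$$
Here $\beta_k$ is the $2^{k+7}$-bump of the set of $k$-markers, $\omega_1$ is a cutoff for $[\frac12,2]$ in $[\frac14,4]$, and $\omega_2$ is a cutoff for $[\frac1{16},40]$ in $[\frac1{32},64]$. We have $\rho_k\leq e^{C2^k}$ with $C$ independent of $\Gamma$. So for large $\Gamma$ the subtracted amount has exponentially small derivative in $\Theta$. On the support, $t\leq256u$.

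\emph{The kicks} $\Kick$ lower $t$ when the counter reaches certain values. Let $\mathcal A_k$, $k\geq k_0$, be the set of odd multiples $a$ of $\delta_k/q$ with $2^{k-8}\leq\Gamma^{-1}\log a\leq2^k$. Let $\gamma_k$ be the $2^{k+3}$-bump of the set of $k$-free points. For $a\in\mathcal A_k$, the kick $(k,a)$ is the time-one map of
\begin{equation}\label{eqn:kick}
	2^{k-1}\gamma_k(x)\,\omega(b')\,\omega\bigl(q(\Theta-a)/2\bigr)\,W_{(2,7)}\bigl(\eta y+2^{-k}(a-z)\bigr)\,(\partial_z-\partial_t),
\end{equation}
where $x=(y,h)$. The supports are disjoint, and $\Kick$ is the product of all these maps. They preserve $\Theta$. On the support, the argument of $W_{(2,7)}$ is within $\frac1{100}$ of $t/2^k$, and so $t>1.9u$. If $x\in\Lambda$ is $k$-free, $b'=0$, $|\Theta-a|\leq1/q$ and $3\leq t/2^k\leq6.5$, the kick lowers $t$ by exactly $2^{k-1}$.

\emph{The drain} $\Drain$ is the time-one map of $\kappa(t)\gamma(x)\omega(b)(U-\partial_t)$. Here $\gamma$ is the $2t_*$-bump of $\Lambda$. The function $\kappa$ takes values in $[0,2]$, is supported in $(-1,2t_*)$, equals $2$ from a point below the fixed point of $t\mapsto\hat t$ up to $t_*$, and has derivative $O(1/t_*)$ beyond that. The field $U$ is a field in the variable $b_1$ such that
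\begin{itemize}
\item $U=\upsilon(z)\partial_z$ for $z\leq2e^{2\Gamma t_*}$, where $|\upsilon|\leq1$, $|\upsilon'|\leq1/t_*$, and $\upsilon=1$ for $z\leq e^{1.5\Gamma t_*}$;
\item $U$ is a positive multiple of $\partial_{b_1}$ for $e^{2\Gamma t_*}\leq z\leq\infty$.
\end{itemize}
The drain preserves $\Theta$ where $\upsilon=1$, and never increases it.

\emph{The push} $\Push$ is needed only for $m>4$. It is the time-one map of a nonnegative multiple of the linear field in $b'$ which contracts the coordinates belonging to $b^-$ and expands those belonging to $b^+$. The multiplier is positive on the supports of $\Reset$, $\Kick$ and $\Drain$, and is otherwise arbitrary.

Finally, let
$$F=g\circ\Reset\circ\Kick\circ\Drain\circ\Push.$$

\subsection{Invariant measures}

\begin{lemma}\label{lem:location}
Let $\mu$ be an ergodic probability measure of $F$ on $M\setminus\{o\}$, other than the mass at the source. Then $\mu$-almost every orbit stays in $\Tube$ and satisfies
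$$x\in\Lambda,\qquad b'=0,\qquad t>t_*,\qquad z\leq e^{\Gamma\max(t,2t_*)},\qquad t/8\leq u\leq3t.$$
\end{lemma}

\begin{proof}
We use repeatedly that a forward invariant set has measure $0$ or $1$, and that a function which is monotone along orbits is almost everywhere constant.

The drain acts on the horseshoes of $g$. So by Proposition \ref{prop:tube}\eqref{tube3}, at least one of the four modifications acts along a typical orbit. By Proposition \ref{prop:tube}\eqref{tube2} the index is constant and the orbit never leaves $\Tube$. Hence $x\in\Lambda$.

The absolute values of the coordinates of $b'$ are monotone. If $b'\neq0$, one of them changes whenever a modification acts, so $b'=0$. The set $|b_1|<\frac12$ is forward invariant. Outside it there are no kicks or resets, and $|b_1|$ does not increase, and decreases when the drain acts. So $|b_1|<\frac12$. The drain therefore has full strength, and if $t\leq t_*$ at some time, then $t$ decreases at every later step. Thus $t>t_*$.

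The set $z\leq e^{\Gamma\max(t,2t_*)}$ is forward invariant and contains the supports of the kicks. Outside it $b_1$ does not decrease, and increases when the drain acts. A typical orbit outside it would see neither kicks nor drain, and would have $t\to\infty$. This proves the bound on $z$, and with it $u\leq3t$.

In one step $\Theta$ now changes by at most $5+\sum_{2^k<4u}\rho_k$, while $\Theta=e^{\Gamma u}$. So for large $\Gamma$ and $k_0$ we have the following.
\begin{equation}\label{eqn:slow}
\parbox{0.85\textwidth}{If $u\geq t_*/512$, then $u$ changes by less than one percent within $10u+\max\{\Delta_k:2^k\leq2u\}$ steps, forward or backward.}
\end{equation}

\emph{Claim. If $t=t_0$ and $7u\leq t_0\leq512u$ at some time, then $t$ falls below $0.95t_0$ within $t_0/100$ steps.}

Suppose not, and choose $k$ with $3.2\leq t_0/2^k\leq6.4$. Throughout these steps $3\leq t/2^k\leq6.5$, and $u$ is well inside $[2^{k-8},2^k]$. The first $n_{k-9}=128\delta_k$ steps contain at most $19$ markers of the levels $k-9,\dots,k+9$. So they contain $3\delta_k$ consecutive $k$-free positions. During these there are no resets and the drain preserves $\Theta$, so the counter advances by exactly $1$ at each step. As $q$ is odd and $\delta_k$ is a power of $2$, any $q$ consecutive elements of $\mathcal A_k$ represent all multiples of $1/q$ modulo $1$, and they span less than $2\delta_k$. So at one of these steps $|\Theta-a|\leq1/q$ for some $a\in\mathcal A_k$. Then $t$ drops by $2^{k-1}>0.07t_0$, a contradiction which proves the claim.

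Since $\Theta$ cannot increase at every step, a typical orbit meets a reset, or meets the drain at a point where $\upsilon<1$. In either case $t\leq256u$ at that moment. By the claim and \eqref{eqn:slow}, the ratio $t/u$ subsequently falls below $7$, and never again exceeds $8$. By recurrence $t\leq8u$ at all times.
\end{proof}

\begin{prop}\label{prop:entropy}
Let $\varepsilon>0$. If $\beta$ is small in terms of $d$ and $\varepsilon$, and $\Gamma$ and $k_0$ are large, then every $F$-invariant probability measure on $M\setminus\{o\}$ has entropy at most $\varepsilon/2$.
\end{prop}

\begin{proof}
It suffices to consider $\mu$ as in Lemma \ref{lem:location}. Then $F$ is a skew product over $\varphi|\Lambda$ with fiber coordinates $(\Theta,t)$. We estimate the entropy of the base and the relative entropy separately. Note that on and near the region $t/8\leq u\leq3t$, we have $\omega_2(t/2^k)=1$ wherever $\omega_1(u/2^k)\neq0$.

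\emph{The base.} Call a time \emph{bad} if it is $k$-aperiodic for the integer $k$ nearest to the current value of $\log_2u$; this $k$ exceeds $k_0$. By Lemma \ref{lem:markers} there is then a $k$-marker within $\Delta_k$ steps. By \eqref{eqn:slow}, the full amount $\rho_k$ is subtracted from the counter at that marker. Each marker serves at most $2\Delta_k+1=\beta\rho_k$ bad times. The counter stays positive and gains at most $1$ per step, so bad times have density at most $\beta$.

Consequently there is $n'$ such that, in a typical sequence of length $L$, all but $2\beta L$ positions begin a string of length $Kn$ with a period $\leq n$, for some $n\in[n_{k_0},n']$. Parse the sequence from the left, taking such a string when possible and a single letter otherwise. For large $k_0$ and $L$ there are at most $3\beta L$ pieces. The sequence is determined by the positions where the pieces begin, the positions where their first periods end, and at most $3\beta L+n'$ letters. So the entropy of the base is at most
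$$3\beta\log d-6\beta\log(3\beta)-2(1-3\beta)\log(1-3\beta),$$
which tends to $0$ with $\beta$.

\emph{The fibers.} Use the Euclidean metric in the coordinates $(\Theta,\,t_*\log t)$. On a uniform neighborhood of the region in Lemma \ref{lem:location}, the fiber maps of $g$, $\Reset$ and $\Drain$ have Lipschitz constant $1+O(1/t_*)$. A kick has Lipschitz constant $O(t_*)$, uniformly in $k$. The implied constants do not depend on $k_0$.

After a kick the counter advances by exactly $1$ per step for a while, and no other kick occurs within $n=\lfloor\delta_{k_0}/2q\rfloor$ steps. Hence the fiber maps of $F^n$ are $Ct_*$-Lipschitz on balls of a fixed radius about typical points. Partition the fiber into small equal squares. Given the base point and the current square, there are at most $(C't_*)^2$ possibilities for the square $n$ steps later. So the relative entropy is at most $\frac2n\log(C't_*)$. As $n$ is asymptotically proportional to $t_*$, this tends to $0$ when $k_0\to\infty$.
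\end{proof}

\section{The Walls}\label{sec:walls}

In this section we conjugate $g\Reset\Kick$ to a map which extends in class $C^r$ to $t=\infty$. For large $k_0$ the supports of $\Reset$ and $\Kick$ lie in the region of Proposition \ref{prop:tube}\eqref{tube4}. So we work in $\R^{m-1}\times(0,\infty)$, where $g=D$. All conjugacies are smooth, and are the identity for small $t$ and for large $|\xi|$.

\subsection{Wall maps}

A \emph{wall} is the graph $t=\tau(\xi)$ of a positive affine function over a closed coordinate box. It comes with a distinguished coordinate $v\neq b_1$ and a standard field $W$ in $v$, supported in the interior of the range of $v$. Its \emph{$k$th dilate} is the graph of $2^k\tau$.

A \emph{move} on a wall is a family $G$ of diffeomorphisms of the box, supported in the interior and depending on $t-\tau(\xi)$ modulo $1$, together with an isotopy $G^s$ from the identity. We let it act on $(\xi,t)$ preserving $t-\tau(\xi)$, so that it commutes with $D$. To \emph{insert} the move is to replace $D$ by $\hat GD\hat G^{-1}$, where $\hat G=G^{\chi(t-\tau(\xi))}$. This changes $D$ only within distance $1$ of the wall, and applies $G$ to the orbits as they cross it.

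\begin{definition}\label{dfn:wallmap}
Take finitely many walls whose dilates are all disjoint. A \emph{wall map} is obtained from $D$ by inserting, on the $k$th dilate of each for all large $k$, a move $G''GG'$ such that
\begin{enumerate}
\item $G$ is the time-one map of $\gamma W$, where $\gamma$ is independent of $v$ and $\|\gamma\|_{C^r}\leq e^{C2^k}$;
\item $G'$ and $G''$ are \emph{small}: they are within $e^{-2^k}$ of the identity in $C^r$.
\end{enumerate}
The constant $C$ must be independent of $k$, and the supports must lie in a fixed compact subset of the interior of the box.
\end{definition}

Call a diffeomorphism \emph{regular at infinity} if it equals $D$ for small $t$ and for large $|\xi|$, and if in the coordinates $(\xi,w)$, $w=1/\log t$, it extends in class $C^r$ to $w=0$ with the same $r$-jet there as $Y\times\mathrm{id}$. Here $Y$ must be the time-one map of a compactly supported smooth field parallel to a coordinate axis.

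\begin{prop}\label{prop:amplify}
Every wall map is conjugate to a map which is regular at infinity, and which can be deformed to $D$ through maps regular at infinity.
\end{prop}

\begin{proof}
Put $\sigma=\log_2t$. In the quotient $\R^{m-1}\times\R/\Z$ by $\sigma\mapsto\sigma+1$, the walls are disjoint cubes transverse to $\partial_\sigma$. Join them in a cycle, through their faces normal to $b_1$, by disjoint arcs nowhere tangent to $\partial_\sigma$. Choose the arcs so that the cycle winds once around $\R/\Z$. Thickening them gives an embedded ribbon $[-1,1]^{m-2}\times\R/\Z$, transverse to $\partial_\sigma$, in which each wall is the part over an arc of $\R/\Z$. We choose the first ribbon coordinate so that on every wall it is a function of $v$ taking $W$ to one fixed field $W_I$, and the others to be independent of $v$. We again call the first coordinate $v$.

Lift the ribbon, let $\sigma'\in\R$ be its last coordinate, and flow from it along $\partial_t$ for the time $c\,2^{\sigma'}s$, $|s|\leq1$. For small $c>0$ this defines an embedding of $[-1,1]^{m-1}\times\R/\Z$ in the quotient. Since $m\geq4$, its core is isotopic to the standard circle. Its framing can be corrected by giving the ribbon a full twist between two walls. So a compactly supported isotopy of the quotient takes it to the standard inclusion. Conjugate by the lift of the resulting diffeomorphism.

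Now $\sigma'=\sigma$, and $D$ is the time-one map of $2^{-\sigma}$ times a field which is periodic in $\sigma$. On the cube $[-1,1]^{m-1}$ it is
$$s\mapsto s+\delta,\qquad\delta=c^{-1}2^{-\sigma}.$$
The walls lie in $s=0$. By a further conjugacy we slide the small moves $G'$ and $G''$ along the orbits of $\partial_t$ to $s=-\frac34$ and $s=\frac34$.

Let $\Pi$ be a function on the cube, independent of $v$, supported in $|s|<\frac12$ and away from the faces in the remaining coordinates. We take $\Pi$ equal to a constant $C_1$ near the supports of the moves $G$. Conjugate by the time $-\Pi/\delta$ map of $V_I$. On the cube, $D$ becomes $s\mapsto s+\delta$ combined with the flow of $V_I$ for the time
$$-\frac{\Pi(s+\delta)-\Pi(s)}{\delta}.$$
This is smooth in $\delta$ up to $\delta=0$, and $\delta$ is a flat function of $w$. So the new $D$ is regular at infinity, with $Y$ the time-one map of $-(\partial_s\Pi)V_I$.

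The last conjugation does not affect the small moves, and it replaces $\gamma$ by $e^{-C_1/\delta}\gamma$. On the $k$th dilates $1/\delta$ is comparable to $2^k$, and the changes of variable cost only a fixed power of $2^k$ in $C^r$ norm. So for large $C_1$ the $C^r$ size of the inserted perturbations, in the coordinates $(\xi,w)$, tends to zero faster than any power of $w$. This proves regularity at infinity; all the conjugacies may be cut off for small $t$.

To deform the map to $D$, first shrink the moves, then let $C_1$ decrease to zero, and finally undo the isotopy of the quotient.
\end{proof}

\subsection{Bringing the kicks to walls}

In the coordinates $(\xi,t)$ a kick is very complicated, since it keeps $\varphi_t(y,h)$ fixed while changing $t$. Proposition \ref{prop:words} allows us to straighten it with boundedly many shears, applied shortly before the kick and undone shortly after.

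\begin{prop}\label{prop:conjugate}
If $\Gamma$ and then $k_0$ are large, $g\Reset\Kick$ is conjugate to a wall map.
\end{prop}

\begin{proof}
Write $\theta$ for $t$ modulo $1$. Multiply the coordinates $y,h$ of the chart by $\eta$, so that the point $(x,b,t)$ of the tube is at $(\eta\varphi_t^{-1}x,b,t)$. Choose $\psi=\psi_{(-1/2,1/2)}$ with $\psi(v)=\eta v$ for $|v|\leq M_0$. Under $\psi\times\psi$, a shear becomes the time-one map of a multiple of a standard field in the square $(-\frac12,\frac12)^2$.

We will use one observation about $b_1=1/\log z$. Suppose a map changes only $z$, is supported in $z\geq e^{\Gamma\tau/10^4}$, and its displacement has $C^r$ norm at most $e^{C\tau}$ in the variable $\log z$ and the remaining coordinates. If $\Gamma$ is large in terms of $C$, and $\tau$ is large, then
\begin{equation}\label{eqn:small}
	\text{the map is within $e^{-2\tau}$ of the identity in $C^r$.}
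\end{equation}
Indeed $\partial_z=-b_1^2z^{-1}\partial_{b_1}$, while $\partial_{b_1}=-(\log z)^2\partial_{\log z}$.

\emph{Step 1: the loaders.} For $a\in\mathcal A_k$ and $2^k\leq p\leq2^{k+3}$, put $\zeta=q(z+p-a)$ and define the word
$$L_{k,a,p}=H\circ Y\circ X_p,$$
where $X_p$ acts in the square, and $Y$ and $H$ are the time-one maps of
\begin{gather*}
	2^{-k}(a-z)\,\omega(h)\,\omega(\zeta/8)\,W_{(-1,9)}(y)\,\partial_y,\\
	10\,e_k\bigl(\eta^{-1}(y-2^{-k}(a-z))\bigr)\,\omega(\zeta/4)\,W_{(-1,11)}(h)\,\partial_h.
\end{gather*}
The function $e_k$ is a sum of rescaled cutoffs, supported in $[-M_0,M_0]$. It equals $1$ on the $y$-intervals of those rectangles $\varphi^n(S_w)$, $n=2^{k-1}$, whose points are $k$-free, and vanishes near the $y$-intervals of the others. All coefficients are also multiplied by $\omega(b'/2)$. If $x\in Q_p$ is $k$-free, $|\zeta|\leq2$ and $b\in[-1,1]^{m-3}$, then
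\begin{equation}\label{eqn:load}
	L_{k,a,p}(\eta\varphi_p^{-1}x,\,b)=\bigl(\eta x+(2^{-k}(a-z),10),\,b\bigr).
\end{equation}

Let $\tau_j=2^{j/J}$, let $\omega_3$ be a cutoff for $[\frac32,\frac{15}2]$ in $[1,8]$, and set
$$s_j(k,p)=\omega_3(p/2^k)\,\omega\Bigl(\frac{J(p-\tau_j)}{10\tau_j}\Bigr),\qquad
L_j=\prod_{k,\ a\in\mathcal A_k,\ p\equiv\theta}L_{k,a,p}^{\,s_j(k,p)}.$$
The factor $(k,a,p)$ is supported in the slab $|z+p-a|\leq\ell/q<\frac1{10}$. The slabs of the nontrivial factors of $L_{j-1}$ and $L_j$ are disjoint. For the same $a$ this is because the values of $p$ differ by integers. For different $a$, let $k$ be the larger level. The levels differ by at most $3$, so the values of $a$ differ by at least $\delta_k/8q$, whereas the values of $p$ differ by at most $22\tau_j/J<\delta_k/80q$.

We may therefore merge the corresponding shears of all factors, the tilt $z\mapsto z+\tilde y/q$ being common to all of them. Thus $L_j$ is a word of bounded length, depending smoothly on $\theta\in\R/\Z$, whose coefficients have $C^r$ norm at most $e^{C\tau_j}$. This $C$ depends on $\Gamma$. The tilt, cut off outside a neighborhood of the square and below the slabs, is small by \eqref{eqn:small}.

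\emph{Step 2: postponing the resets.} Let $\Reset_t^s$ denote the action of $\Reset$ on the slice at height $t$, with its displacement multiplied by $s$. Let $P(\sigma)$ be the composition of the maps $\Reset_{t'}^{\chi(\sigma-t')}$ over all $t'\equiv\theta$, in increasing order. The map $(\xi,t)\mapsto(P(t)\xi,t)$ conjugates $D$ to $D\Reset$. We will apply the resets in batches, at values of $\theta$ for which the loaders have no tilted shears.

Choose the switching time $p_n$ to be an integer if $\tau_j\leq n<\tau_{j+100}$ for some $j\equiv0\pmod{200}$, and a half-integer otherwise. For $j\equiv50\pmod{200}$, let $\chi_j(\theta)\in[0,1]$ vanish within $\frac18$ of $0$ and equal $1$ at distance at least $\frac14$ from $0$. For $j\equiv150$ use the translate of this function by $\frac12$, and for all other $j$ let $\chi_j=0$. Starting with $\sigma_j=\tau_j$ at a height below all resets, define
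$$\sigma_j=(1-\chi_j)\sigma_{j-1}+\chi_j\tau_j,\qquad R_j=P(\sigma_j)P(\sigma_{j-1})^{-1}.$$
Then $\tau_{j-200}\leq\sigma_j(\theta)\leq\tau_j$. The map $R_j$ is a composition of $O(\tau_j)$ maps to which \eqref{eqn:small} applies with $C$ independent of $\Gamma$, so it is small.

Write $L_{j-1}=L''L'$, where $L''$ collects the maps $H$. We claim that
\begin{equation}\label{eqn:commute}
	L_{j-1}R_jL_{j-1}^{-1}=L'R_jL'^{-1}.
\end{equation}
It suffices to show that $L''$ is the identity on the image under $L'$ of the support of $R_j$. For $\theta$ in the support of $\chi_j$, Proposition \ref{prop:words}(2) shows that $L'$ preserves $z$. Consider a value of $z$ at which the map $H$ of a factor $(k,a,p)$ is nontrivial. There $|\zeta|\leq4$, and $X_p$ and $Y$ are fully switched on. A point in the support of $R_j$ lies on a $D$-orbit which meets the support of some $\beta_{k'}$ at a height $t'$ with $|t'-p|\leq200\tau_j/J<\delta_k$. The cutoff $\omega_2$ forces $|k'-k|\leq9$. At height $p$ this orbit is therefore at a point $x\in Q_p$ which is not $k$-free. By Proposition \ref{prop:words}(1), $L'$ takes our point to $\eta x+(2^{-k}(a-z),0)$, where the coefficient of $H$ vanishes. This proves \eqref{eqn:commute}.

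\emph{Step 3: the horizontal walls.} By \eqref{eqn:commute},
\begin{equation}\label{eqn:operation}
	L_jR_jL_{j-1}^{-1}=(L_jL_{j-1}^{-1})(L'R_jL'^{-1}).
\end{equation}
We have $s_j=s_{j-1}$ for $|p-\tau_j|\leq4\tau_j/J$. So in $L_jL_{j-1}^{-1}$ we may multiply both exponents by $1-\omega(J(p-\tau_j)/4\tau_j)$ without changing the product. Then every map in the word \eqref{eqn:operation} is supported in $|h|\leq1$, except for the maps $H$. These are supported where
$$|2^ky-\tau_j|\geq\tfrac32\,\tau_j/J\qquad\text{for all }k.$$
Introduce the \emph{slanted walls}
$$\Sigma_k=\{t=2^ky,\ \ \tfrac32\leq y\leq\tfrac{15}2,\ \ 9\leq h\leq11,\ \ b\in[-3,3]^{m-3}\},$$
with the field $W_{(2,7)}$ in $y$. Since $\tau_j-\tau_{j-1}<\tau_j/J$, we can place the successive maps of the word \eqref{eqn:operation} on horizontal walls at distinct heights in $(\tau_{j-1},\tau_j)$ which miss all the $\Sigma_k$. Each map $H$ is first split into boundedly many pieces, according to the components of the allowed range of $y$. The arrangement of walls can be taken invariant under $j\mapsto j+J$, $t\mapsto2t$, and the moves are of the kind in Definition \ref{dfn:wallmap}.

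For $\tau_{j-1}\leq t\leq\tau_j$, let $G_t$ be the part of the word \eqref{eqn:operation} which has been applied at height $t$, and set
$$\mathcal H(\xi,t)=\bigl(G_t\,L_{j-1}\,P(\sigma_{j-1})\,P(t)^{-1}\xi,\ t\bigr).$$
These formulas fit together to a diffeomorphism. It conjugates $D\Reset$ to $D$ with the horizontal moves inserted.

\emph{Step 4: the kicks.} The kick $(k,a)$ acts at most once on each $D$-orbit, at a point $(x,b,p)$ of the tube with $|\zeta|<2$. Extend it along these orbits so as to commute with $D$. We first apply it instead where the orbit crosses
\begin{equation}\label{eqn:slide}
	\Theta-a=2^k\eta y,\qquad x=(y,h),
\end{equation}
and we do so gradually, as in the insertion of a move. This changes the map by a conjugacy, which applies the kick or its inverse between the old and the new position. Indeed that region is invariant under the kick, and its extent along orbits is at most $2^k/J$, so it meets no other kick and no reset.

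Now consider a point in the support of the displaced kick, at a height $t\in[\tau_{j-1},\tau_j]$. As $x$ is $k$-free, $P(\sigma_{j-1})P(t)^{-1}$ is the identity there. Also $s_{j-1}(k,p)=1$, so $L_{j-1}$ is given by \eqref{eqn:load}. It takes the hypersurface \eqref{eqn:slide} into $\Sigma_k$, near which $G_t$ is the identity. Thus $\mathcal H$ is given by \eqref{eqn:load} on the whole support. In the new coordinates the field \eqref{eqn:kick} is
$$\tfrac12\gamma_k(x)\,\omega(b')\,\omega(\zeta/2)\,W_{(2,7)}(y)\,\bigl(2^k\partial_z-2^k\partial_t-\partial_y\bigr),$$
where
$$x=\eta^{-1}\bigl(2^{-k}(z+2^ky-a),\ h-10\bigr),\qquad\zeta/q\equiv(z+2^ky)+(t-2^ky)-a\pmod1.$$
This field preserves $t-2^ky$ and $z+2^ky$. Apart from the factor $W_{(2,7)}(y)$, its coefficient depends only on $h$, $b'$, $z+2^ky$, and $t-2^ky$ modulo $1$. The supports for different $a\in\mathcal A_k$ are disjoint.

Let $G'$ be the map $z\mapsto z+2^ky$, cut off near the boundary of the wall and for $z\leq e^{\Gamma2^{k-9}}$. It is small by \eqref{eqn:small}. The kicks of level $k$ together form the move $G'^{-1}GG'$ on $\Sigma_k$, where $G$ is the time-one map of $\gamma W_{(2,7)}$ with $\gamma$ independent of $y$ and $\|\gamma\|_{C^r}\leq e^{C2^k}$. So the conjugated map is a wall map.
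\end{proof}

\section{Proof of Main Theorem}\label{sec:main}

We now assemble the pieces. Isotope the given diffeomorphism to the map $g$ of Proposition \ref{prop:tube}. If $\Lambda$ is empty, then $\ent(g)=0$ and we are done. Otherwise choose $\beta$, then $\Gamma$, then $k_0$, so that Propositions \ref{prop:entropy} and \ref{prop:conjugate} both apply.

By Propositions \ref{prop:conjugate} and \ref{prop:amplify}, there is a diffeomorphism $\Phi$ of $M\setminus\{o\}$ such that $f_1=\Phi\,g\Reset\Kick\,\Phi^{-1}$ is regular at infinity. Use the coordinate $w=1/\log t$ to identify $M\setminus\{o\}$ radially with the complement in $M$ of a small closed ball $B$. Then $f_1$ extends in class $C^r$ to $\partial B$, where it is the time-one map of a field parallel to a coordinate axis of the chart. Extend $f_1$ over $B$ as the time-one map of the same field on the concentric spheres, multiplied by a function of the radius which is $1$ near $\partial B$ and $0$ near the center. This gives a $C^r$ diffeomorphism of $M$. Every orbit in $B$ moves monotonically along a segment, so all invariant measures in $B$ have entropy zero.

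The deformation in Proposition \ref{prop:amplify} extends over $B$ in the same way. It joins $f_1$ to the map which is $g$ on the complement of $B$ and the identity on $B$. That map differs from $g$ by a radial diffeomorphism supported near $o$. Hence $f_1$ is isotopic to $g$.

The drain has compact support in $M\setminus\{o\}$. The conjugacy $\Phi$ does not depend on the push, so we may choose the multiplier of the push to decay so fast that $\Phi\Push\Phi^{-1}$ is the time-one map of a field extending smoothly by zero over $B$. Then
$$f=f_1\circ\Phi\,\Drain\Push\,\Phi^{-1}$$
is a $C^r$ diffeomorphism of $M$ isotopic to $g$. It preserves $B$, and on $M\setminus B$ it is conjugate to $F$. By Proposition \ref{prop:entropy}, every invariant probability measure of $f$ has entropy at most $\varepsilon/2$. The variational principle gives $\ent(f)<\varepsilon$, which proves Theorem \ref{thm:main}. \qed

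\end{document}
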